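# Two-variable Weyl modules of arbitrary highest weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin and Loktev computed the local Weyl modules of $\mathfrak{sl}_r\otimes\mathbb C[x,y]$ of highest weight $m\omega_1$, and later conjectured an answer for every highest weight. We identify every such module with the Chow group of an explicit projective variety. We deduce the conjecture, with closed character formulas, for all weights $m\omega_k$ and $m\omega_k+\omega_{k\pm1}$. We also show that the conjecture is false in general.

## 1. Introduction

Let $r\ge2$, $V=\mathbb C^r$ and $A=\mathbb C[x,y]$. For a dominant weight $\lambda$, the local Weyl module $W(\lambda)$ of $\mathfrak{sl}_r\otimes A$ is generated by a vector $w$ with relations
$$(\mathfrak n_+\otimes A)w=0,\qquad (h\otimes p)w=\lambda(h)p(0)w,\qquad f_i^{\lambda(h_i)+1}w=0 .$$
It is finite-dimensional, and every local Weyl module on a smooth affine surface is a tensor product of such modules [FL1].

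Write $\lambda=\omega_{b_1}+\dots+\omega_{b_l}$ with $r>b_1\ge\dots\ge b_l\ge1$, and put
$$P(\lambda)=\bigoplus_a\Lambda^{a_1}V\otimes\dots\otimes\Lambda^{a_l}V .$$
The sum is over sequences with $a_1+\dots+a_s\ge b_1+\dots+b_s$ for all $s$, with equality for $s=l$.

### Previous results

In one variable the Weyl modules are known for all $\lambda$ [CP, CL, FoLi]. In two variables the following is known.

* Using Haiman's theorem on diagonal coinvariants [H], Feigin and Loktev [FL1] proved $W(m\omega_1)\cong P(m\omega_1)$ as $\mathfrak{sl}_r$-modules. The dimension is the higher Catalan number $\frac1{m+1}\binom{(m+1)r}{m}$.
* In [FL2] they constructed, for every $\lambda$, a quotient of $W(\lambda)$ that is isomorphic to $P(\lambda)$ over $\mathfrak{sl}_r$. They conjectured that this quotient is all of $W(\lambda)$ [FL2, Conjecture 1]; see also [L].

To my knowledge, $m\omega_1$ and its dual were the only rays of weights on which the conjecture was known, and no counterexample was known. Related work treats the infinite-dimensional level one toroidal Weyl module [Ko] and the Garsia–Haiman quotients of $W(m\omega_1)$ [KM, Gr].

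### New results

Grade $R=\mathbb C[u,v]$ by $\mathbb Z/r$, with $\deg u=1$ and $\deg v=-1$. Let $X(\lambda)$ be the projective variety of all graded ideals $I\subseteq R$ containing
$$\prod_{j=1}^l\,(u^{r-b_j},v^{b_j}).$$
Varieties may be reducible and disconnected. We write $CH$ for the total Chow group with complex coefficients.

**Theorem 1.** For every dominant $\lambda$ there is an isomorphism $W(\lambda)\cong CH(X(\lambda))$. After a cyclic relabelling of indices, it intertwines the operators $e_{j,k},h_{j,k}$ of §2 with the Hecke operators and Chern characters of §4.

**Theorem 2.** Let $1\le k<r$, $m\ge0$ and $\omega_0=\omega_r=0$. The Feigin–Loktev conjecture holds for $\lambda=m\omega_k$ and for $\lambda=m\omega_k+\omega_{k\pm1}$. The characters are
$$\sum_{m\ge0}\operatorname{ch}W(m\omega_k)\,z^m=\exp\sum_{j\ge1}\frac{z^j}{j}\operatorname{ch}\Lambda^{jk}(V^{\oplus j}),$$
$$\operatorname{ch}W(m\omega_k+\omega_{k\pm1})=\frac1{m+1}\operatorname{ch}\Lambda^{(m+1)k\pm1}\big(V^{\oplus(m+1)}\big).$$
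In particular,
$$\dim W(m\omega_k+\omega_{k\pm1})=\frac1{m+1}\binom{(m+1)r}{(m+1)k\pm1}.$$

**Theorem 3.** Let $\lambda=2\omega_N+\omega_{2N}+2\omega_{3N}+2\omega_{4N}$ and $r\ge22N$. The multiplicity of $\Lambda^{18N}V$ is at least $(N+1)^7/12$ in $W(\lambda)$ and at most $7840(N+1)^6$ in $P(\lambda)$. Hence the Feigin–Loktev conjecture fails for every $N\ge10^5$.

The theorem of [FL1] is the case $k=1$, with the minus sign, of Theorem 2. We do not use [H]. By [FL1], the zero weight space of $W(n\omega_1)$ for $r=n$ is the diagonal coinvariant ring, so we also obtain an independent proof that this ring has dimension $(n+1)^{n-1}$. We do not obtain a closed dimension formula for every $\lambda$.

### Method

We show that both sides of Theorem 1 satisfy the same Demazure recursion. The algebraic half follows the pattern of Joseph's presentation of Demazure modules [J] and of [FoLi]. The varieties are instances of Savage's Demazure quiver varieties [Sa], and the operators are those of Ginzburg, Nakajima and Varagnolo [CG, N, V].

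The key step, Proposition 7, realizes our varieties, up to a trivial factor, as open subsets of varieties paved by affine spaces. It uses a lattice description of ideals in the spirit of [BFN, GK].

We use refined Gysin maps and their functoriality and commutativity [Fu, Ch. 6]. We also use that the Chow group of a variety paved by affine spaces has the cell closures as a basis [Fu, Ex. 19.1.11].

## 2. A Demazure recursion

### The functor $D$

Let $\mathfrak s=\mathfrak{sl}_2[y]$, with basis $e_k=ey^k$, $h_k=hy^k$, $f_k=fy^k$. Let $\mathfrak b$ be the span of the $e_k$ and $h_k$. Call a module *bounded* if $h_0$ acts semisimply with finitely many eigenvalues, all integers.

Restriction from bounded $\mathfrak s$-modules to bounded $\mathfrak b$-modules has a left adjoint $D$, which is therefore right exact. Explicitly, $D(M)$ is the quotient of $U(\mathfrak s)\otimes_{U(\mathfrak b)}M$ by the submodule $Z_c$ generated by the weights less than $-c$, for $c\gg0$. This submodule does not depend on $c$, because the weights of a bounded $\mathfrak s$-module are symmetric.

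For $t\ge0$, let $\mathbb C_t$ be the character $h_k\mapsto t\delta_{k0}$ of $\mathfrak b$. Then $D(\mathbb C_t)$ is the one-variable Weyl module, of dimension $2^t$ [CP]. For a finite-dimensional $\mathfrak s$-module $M$, adjunction gives $D(M\otimes\mathbb C_t)=M\otimes D(\mathbb C_t)$. Hence
$$\dim D(M\otimes\mathbb C_t)=2^t\dim M. \tag{1}$$

### Rank one relations

For $m\ge0$, let $\mathcal R_m\subset S(A)=U(e\otimes A)$ be the annihilator of the lowest weight vector of the $\mathfrak{sl}_2\otimes A$-module $W(m\omega_1)$. It is a homogeneous ideal, and $\mathcal R_0$ is the augmentation ideal. Put $\mathcal R_m=\mathcal R_0$ for $m<0$. For a root vector $E$, write $\mathcal R_m(E)$ for the corresponding ideal of $U(E\otimes A)$.

**Lemma 4.** For $m\ge1$, the endomorphism of $S(A)$ induced by $p\mapsto xp$ maps $\mathcal R_{m-1}$ into $\mathcal R_m$.

*Proof.* Write $z_j=(x_j,y_j)$. Let $\mathcal C_m\subset A^{\otimes m}=\mathbb C[z_1,\dots,z_m]$ be the ideal generated by the symmetric polynomials without constant term. Regard $g\in S^s(A)$ as a symmetric polynomial in $z_1,\dots,z_s$.

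By [FL1, §2.1], $W(m\omega_1)$ is the quotient of $S^m(\mathbb C^2\otimes A)$ by the action of the symmetric polynomials without constant term. Thus $g\in\mathcal R_m$ if and only if $s>m$ or $g\in\mathcal C_m$.

Let $\mathfrak m=(x,y)$ and $p_1,\dots,p_m\in\mathfrak m$. Expanding the Fogarty–Benson identity [Fo]
$$\sum_{j=1}^m\prod_{i=1}^m\big(p_i(z_i)-p_i(z_j)\big)=0$$
gives $m\prod_ip_i(z_i)\in\mathcal C_m$. So $\mathfrak m^{\otimes m}\subset\mathcal C_m$.

Now let $g\in\mathcal R_{m-1}\cap S^s(A)$. Its image is $x_1\cdots x_sg$, which lies in $\mathcal R_m$ if $s\ge m$.

If $s<m$, write $g=\sum c_\alpha P_\alpha$ in $A^{\otimes(m-1)}$, with $P_\alpha$ symmetric and without constant term. By averaging, take $c_\alpha$ symmetric in $z_{s+1},\dots,z_{m-1}$. Lift $P_\alpha$ to a symmetric polynomial $\tilde P_\alpha$ in $m$ points. Lift $c_\alpha$ to a polynomial $\tilde c_\alpha$ symmetric in $z_{s+1},\dots,z_m$.

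Then $G=g-\sum\tilde c_\alpha\tilde P_\alpha$ vanishes at $z_m=0$, and by symmetry at $z_j=0$ for each $j>s$. Hence $x_1\cdots x_sG\in\mathfrak m^{\otimes m}\subset\mathcal C_m$, and so $x_1\cdots x_sg\in\mathcal C_m$. ∎

### The modules $U(\xi)$

In $\mathfrak{gl}_r\otimes A[x^{-1}]$ put $E_{a+sr,\,b+tr}=E_{ab}x^{t-s}$ for $1\le a,b\le r$. Let $\mathfrak I=\sum_{a\le b}E_{ab}A$.

Let $\xi=(\xi_a)_{a\in\mathbb Z}$ be integers with $\xi_{a+r}=\xi_a-1$. Define $U(\xi)$ as the $\mathfrak I$-module generated by $w$ with relations
$$(E_{aa}p)w=\xi_ap(0)w\quad(1\le a\le r),\qquad \mathcal R_{\xi_b-\xi_a}(E_{ab})w=0\quad(a<b<a+r). \tag{2}$$
For $j\in\mathbb Z/r$ it carries the operators
$$e_{j,k}=E_{j,j+1}y^k,\qquad h_{j,k}=(E_{jj}-E_{j+1,j+1})y^k+\delta_{j0}\delta_{k0}.$$
As a space with these operators, $U(\xi)$ depends only on the differences $\xi_j-\xi_{j+1}$. The construction is invariant under shifting all indices by one: use the automorphism $E_{ab}\mapsto E_{a+1,b+1}$ and a twist by a character of $\mathfrak I$.

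Suppose $\xi_1\le\dots\le\xi_r$, and let $W(\lambda)$ have lowest weight $(\xi_1,\dots,\xi_r)$. Consider the lowest weight Verma module $U(\mathfrak n_+A)w$. In it, the subspace $\mathcal R_{\xi_{j+1}-\xi_j}(E_{j,j+1})w$ is the submodule generated by the $j$-th integrability relation under the $j$-th copy of $\mathfrak{sl}_2\otimes A$. It is stable under the Cartan currents and killed by the other negative simple root currents. Hence
$$W(\lambda)=U(\mathfrak n_+A)\Big/\sum_{j=1}^{r-1}U(\mathfrak n_+A)\,\mathcal R_{\xi_{j+1}-\xi_j}(E_{j,j+1}). \tag{3}$$
The lowest weight vector of $W(\lambda)$ satisfies (2), and $U(\xi)=U(\mathfrak n_+A)w$ by PBW. Therefore
$$U(\xi)\cong W(\lambda)\qquad\text{if }\xi_1\le\dots\le\xi_r. \tag{4}$$

Write $D_i$ for $D$ applied to the operators $e_{i,k},h_{i,k}$. Let $c_{ji}=2\delta_{ji}-\delta_{j,i+1}-\delta_{j,i-1}$, with indices in $\mathbb Z/r$. Let $s_i$ exchange $\xi_a$ and $\xi_{a+1}$ for all $a\equiv i$.

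**Proposition 5.** Suppose that $\xi_i>\xi_{i+1}$ and that $U(\xi)$ is finite-dimensional. Then $U(s_i\xi)\cong D_iU(\xi)$. The canonical map $U(\xi)\to U(s_i\xi)$ commutes with all $e_{j,k},h_{j,k}$, and on $U(s_i\xi)$ we have
$$[e_{j,k},f_{i,k'}]=0\quad(j\ne i),\qquad [h_{j,k},f_{i,k'}]=-c_{ji}f_{i,k+k'}. \tag{5}$$

*Proof.* After shifting indices, assume $1\le i<r$. Put
$$\xi'=s_i\xi,\quad m=\xi_i-\xi_{i+1},\quad e=E_{i,i+1},\quad f=E_{i+1,i},\quad \mathfrak P=\mathfrak I\oplus f\,\mathbb C[y].$$
Abbreviate $\mathcal R_{ab}=\mathcal R_{\xi'_b-\xi'_a}(E_{ab})$.

*Step 1: $U(\xi')$ is the $\mathfrak P$-module generated by $w'$ with the relations (2) for $\xi'$ and $(fA)w'=0$.*

Let $M$ be the $\mathfrak P$-module with only the Cartan relations and $(fA)w'=0$. By PBW, it is the $\mathfrak I$-module with the Cartan relations and $(fxA)w'=0$. These relations are among (2). So $U(\xi')=M/M'$, where $M'=\sum U(\mathfrak I)\mathcal R_{ab}w'$.

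We must show that $M'$ is stable under $fA$. By PBW it suffices to show $(fp)\mathcal R_{ab}w'\subset M'$ for all $p\in A$. This is clear in three cases:

* $f$ commutes with $E_{ab}$;
* $(a,b)=(i+1,i+r)$, where $\mathcal R_{ab}w'=0$;
* $(a,b)=(i,i+1)$, where $\mathcal R_{ab}w'$ is an $\mathfrak{sl}_2\otimes A$-submodule.

Up to translation by $r$, two cases remain.

Suppose $a=i$ and $i+1<b<i+r$. Then $[f,E_{ib}]=E_{i+1,b}$, which commutes with $E_{ib}$. If $\xi'_b\le\xi'_{i+1}$, then $(E_{i+1,b}A)w'\subset M'$ and we are done. Otherwise $\xi'_i<\xi'_{i+1}<\xi'_b$. Consider the Weyl module with this lowest weight for the copy of $\mathfrak{sl}_3$ on the indices $i,i+1,b$. The elements of $[fp,\mathcal R_{ib}]$ involve only positive root currents of this $\mathfrak{sl}_3$, and they kill the lowest weight vector. By (3) they lie in the left ideal generated by $\mathcal R_{i,i+1}$ and $\mathcal R_{i+1,b}$, as required.

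Suppose $b=i+1$ and $i+1-r<a<i$. Then $[f,E_{a,i+1}]=-E_{ai}$, which commutes with $E_{a,i+1}$. If $\xi'_a\ge\xi'_i$, then $(E_{ai}A)w'\subset M'$. Otherwise $\xi'_a<\xi'_i<\xi'_{i+1}$, and the same argument applies on the indices $a,i,i+1$.

*Step 2: reflection.*

The module $U(\xi')$ is integrable for $\langle e,h,f\rangle$. Apply the simple reflection to $w'$ and to the presentation of Step 1. We find that $U(\xi')$ is generated over $\mathfrak P$ by a vector $w$ with the relations (2) for $\xi$, with one change: $\mathcal R_{m-1}(fx)w=0$ is replaced by $\mathcal R_m(f)w=0$.

By Lemma 4, the new relation implies the old one. Given the other relations, the new one is equivalent to $f^{m+1}w=0$. Thus $U(\xi')$ is the quotient of $U(\mathfrak P)\otimes_{U(\mathfrak I)}U(\xi)$ by the submodule generated by $f^{m+1}w$. Equivalently, it is the largest $\mathfrak P$-quotient that is bounded for $h$.

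By PBW, this induced module equals $U(\mathfrak s)\otimes_{U(\mathfrak b)}U(\xi)$. The eigenvalues of $\operatorname{ad}h$ on $\mathfrak P$ lie in $[-2,2]$, so $\mathfrak PZ_{c+2}\subset Z_c$. Since $Z_c=Z_{c+2}$ for large $c$, it is a $\mathfrak P$-submodule. The largest bounded quotient is therefore $D_iU(\xi)$. The relations (5) hold in $\mathfrak P$. ∎

## 3. Hecke operators

Let $\alpha:Q\to K$ be a map of vector bundles on a variety $X$.

* Let $P^+\subset\mathbb P(Q)$ parametrize lines $\ell\subset Q$ killed by $\alpha$. It is the zero locus of a section $s$ of $\ell^*\otimes K$.
* Let $P^-\subset\mathbb P^*(K)$ parametrize quotient lines $K\to\ell$ that kill the image of $\alpha$. It is the zero locus of a section $s$ of $Q^*\otimes\ell$.

Let $p$ denote the projection of either projective bundle. Given proper maps $q:P^\pm\to X$, define operators on $CH(X)$ by
$$e_k\ \text{or}\ f_k=q_*\big(c_1(\ell)^k\cap s^!p^*(\cdot)\big),\qquad h_k=k!\,(\operatorname{ch}_kK-\operatorname{ch}_kQ). \tag{6}$$
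Here $e_k$ uses $P^+$ and $f_k$ uses $P^-$.

The basic example is the following. Let $B$ be a variety with a vector bundle $E$ of locally constant rank $N$ and an endomorphism $\eta$ of $E$. Suppose we are also given a bundle map to $E$ whose fibrewise image $S$ is killed by $\eta$. Set
$$Y'_B=\{(b,K):\operatorname{im}\eta_b\subset K\subset\ker\eta_b\},\qquad Y_B=\{(b,K)\in Y'_B:S_b\subset K\},$$
where $K$ is a subspace of $E_b$ of any dimension. Take $Q=E/K$, and let $\alpha$ be induced by $\eta$. The maps $q$ enlarge or shrink $K$ by the line $\ell$.

All the operators (6) act on $CH(Y'_B)$, and $e_k,h_k$ act on $CH(Y_B)$. They commute with push-forward from $Y_B$ to $Y'_B$, with push-forward from closed subsets of $B$, and with flat pull-back in $B$.

**Lemma 6.**

(a) The operators $e_k$, $h_k$, $(-1)^{N-1}f_k$ make $CH(Y'_B)$ an $\mathfrak s$-module. The operators $e_k,h_k$ make $CH(Y_B)$ a $\mathfrak b$-module.

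(b) The resulting map $\gamma_B:D\,CH(Y_B)\to CH(Y'_B)$ is surjective.

(c) If $\gamma_B$ is bijective, then so is $\gamma_{B^\circ}$ for every open $B^\circ\subset B$.

(d) Let $E$ be a vector space with a basis $(w_b)$, and fix integers $a_b\le1$. Let $S$ be spanned by the $w_b$ with $a_b=1$. Let $B$ be the vector space of all $\eta$ sending each $w_b$ into the span of the $w_{b'}$ with $a_{b'}>a_b$. Then $Y'_B$ is paved by $2^N$ affine spaces, and $\dim D\,CH(Y_B)=2^N$.

*Proof.* (a) Let $\mathcal T=\bigsqcup_dT^*\mathrm{Gr}(d,N)$ and $\mathcal Z=\mathcal T\times_{\mathfrak{gl}_N}\mathcal T$. Convolution, defined as in [CG, §2.7] with refined Gysin maps, makes $CH^{GL_N}(\mathcal Z)$ an algebra. Passing to the frame bundle of $E$ shows that it acts on $CH(Y'_B)$. Likewise the closed subvariety $\mathcal Z^+$, where the source subspace lies in the target subspace, gives an algebra acting on $CH(Y_B)$. Over $\mathcal T$ the sections $s$ are transversal, so (6) is convolution with classes in these algebras.

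Both $\mathcal Z$ and $\mathcal Z^+$ are paved by torus-stable affine spaces. By localization [EG], both algebras act faithfully on the span of the fixed points $[J]$, $J\subset\{1,\dots,N\}$, over $\mathbb C(t_1,\dots,t_N)$. There
$$e_k[J]=\sum_{a\notin J}t_a^k\frac{\prod_{c\in J}(t_c-t_a)}{\prod_{d\notin J\cup a}(t_d-t_a)}[J\cup a],\qquad f_k[J]=\sum_{a\in J}t_a^k\frac{\prod_{d\notin J}(t_a-t_d)}{\prod_{c\in J\setminus a}(t_a-t_c)}[J\setminus a].$$
In the basis $|J\rangle=[J]/\prod_{c\in J,\,d\notin J}(t_d-t_c)$ these become
$$e_k|J\rangle=(-1)^{|J|}\sum_{a\notin J}t_a^k|J\cup a\rangle,\qquad f_k|J\rangle=(-1)^{N-|J|}\sum_{a\in J}t_a^k|J\setminus a\rangle .$$
Also $h_k$ acts by $\sum_{a\in J}t_a^k-\sum_{a\notin J}t_a^k$. After multiplying $f_k$ by $(-1)^{N-1}$ and changing signs of basis vectors, this is the tensor product of the evaluation modules $\mathbb C^2(t_a)$.

(b) By the localization sequence we may stratify $B$. So assume that $E$ is trivial, that $\eta$ is constant, and that $\eta^2=0$. Then $Y'_B$ is the product of $B$ with the Grassmannians of $\ker\eta/\operatorname{im}\eta$, so we may take $B$ to be a point.

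The point $K=\ker\eta$ lies in $Y_B$. Apply $f_{k_j}\cdots f_{k_1}$ to its class. By the excess intersection formula, the result is the push-forward from a flag variety of $\prod_at_a^{k_a}\prod_{a<b}(t_b-t_a)$, where $t_1,\dots,t_j$ are the Chern roots of $\ker\eta/K$. This push-forward is $\pm\sum_{\sigma\in S_j}\prod_at_{\sigma(a)}^{k_a}$. Such classes span the Chow group of the Grassmannian.

(c) Let $C=B\setminus B^\circ$. By right exactness, $D\,CH(Y_{B^\circ})$ is the quotient of $D\,CH(Y_B)$ by the image of $D\,CH(Y_C)$. Similarly, $CH(Y'_{B^\circ})$ is the quotient of $CH(Y'_B)$ by the image of $CH(Y'_C)$. By (b) for $C$, the isomorphism $\gamma_B$ identifies the two images.

(d) Choose a Borel subgroup of $GL(E)$ normalizing the space $B$. Over each of its $2^N$ Schubert cells, $Y'_B$ is a vector bundle. This gives the paving.

Let $\bar Y'$ be the analogous variety for $E/S$. Then $Y_B\to\bar Y'$ is a vector bundle with fibre $\operatorname{Hom}(Q,S)$. Pull-back along it commutes with $e_k$. Indeed, after imposing the vanishing of the section of $\ell^*\otimes K/S$, the remaining section of $\ell^*\otimes S$ cuts out the subbundle $\operatorname{Hom}(Q/\ell,S)$.

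Since $S$ is a trivial bundle, $CH(Y_B)\cong CH(\bar Y')\otimes\mathbb C_t$ as $\mathfrak b$-modules, where $t=\dim S$. By (a) and the paving, $CH(\bar Y')$ is an $\mathfrak s$-module of dimension $2^{N-t}$. Now apply (1). ∎

## 4. Proof of Theorem 1

### Cores

Regard a partition $\kappa$ as a finite set of monomials $u^av^b$, called boxes. Let $J_\kappa$ be the ideal spanned by the other monomials. Let $X_\kappa$ be the variety of graded ideals containing $J_\kappa$. For a graded ideal $I$ put $d_j(I)=\dim(R/I)_j$.

An *$r$-core* is a partition with no hook length divisible by $r$. We use two standard consequences of the abacus description [JK, §2.7].

* Every nonempty core $\kappa'$ arises, for some $i$, from a smaller core $\kappa$ with no removable box of degree $i$, by adding all addable boxes of degree $i$.
* The differences $d_j(J_\mu)-d_{j-1}(J_\mu)$ determine the core of a partition $\mu$.

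We also need the following rigidity property.

**(R)** *Let $\kappa$ be a core. If a graded ideal $J$ has colength at most $|\kappa|$ and the same differences $d_j-d_{j-1}$ as $J_\kappa$, then $J=J_\kappa$.*

Indeed, a monomial degeneration $J_\mu$ of $J$ has core $\kappa$ and $|\mu|\le|\kappa|$, so $\mu=\kappa$. The degrees occurring in the tangent space of the Hilbert scheme at $J_\kappa$ are the hook lengths and their negatives. None is zero modulo $r$. So $J_\kappa$ is isolated among graded ideals, and the degeneration is constant.

### Operators on $CH(X_\kappa)$

All ideals in this section contain a power of $u$. We may therefore replace $R$ by $\mathcal O[v]$, where $\mathcal O=\mathbb C[[u]]$.

Choose $m$ with $v^m\in J_\kappa$. Let $I_{<m}$ and $I_{\le m}$ be the parts of $I$ of $v$-degree $<m$ and $\le m$. They are free $\mathcal O$-modules. Multiplication by $v$ gives maps of vector bundles on $X_\kappa$,
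$$Q_j=(I_{<m}/uI_{<m})_{j+1}\longrightarrow K_j=(I_{\le m}/uI_{\le m})_j . \tag{7}$$
Lines in the kernel correspond to ideals $I^+\supset I$ with one-dimensional quotient of degree $j$. Quotient lines of the cokernel correspond to ideals $I^-\subset I$ with one-dimensional quotient of degree $j$.

Thus (6) defines operators $e_{j,k}$ and $h_{j,k}$ on $CH(X_\kappa)$. It also defines $f_{j,k}$ when $\kappa$ has no addable box of degree $j$, since then every $I^-$ contains $J_\kappa$. Increasing $m$ adds to (7) an isomorphism of trivial bundles, which does not change the operators.

Counting dimensions gives
$$\operatorname{rk}K_j-\operatorname{rk}Q_j=\delta_{j0}+d_{j-1}-2d_j+d_{j+1}. \tag{8}$$
At $I=J_\kappa$ this is the number $\beta_j(\kappa)$ of addable minus removable boxes of degree $j$.

We normalize signs by multiplying $e_{j,k}$ by $(-1)^{d_{j-1}}$ and $f_{j,k}$ by $(-1)^{d_{j+1}+\delta_{j0}+1}$. Neither sign changes under the operators with index $j$. By (8), their product is the sign $(-1)^{N-1}$ of Lemma 6(a), with $N=\operatorname{rk}K_j+\operatorname{rk}Q_j$. So Lemma 6 applies equally with this normalization.

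Fix cores $\kappa\subset\kappa'$ and a degree $i$ as above. Note that $J_{\kappa'}$ is generated by the components $(J_\kappa)_j$ with $j\ne i$.

**Proposition 7.** The operators with index $i$ make $CH(X_\kappa)$ a $\mathfrak b$-module and $CH(X_{\kappa'})$ an $\mathfrak s$-module. Push-forward induces an isomorphism $D_iCH(X_\kappa)\cong CH(X_{\kappa'})$.

*Proof.* Choose $m$ with $v^m\in J_\kappa$ and $-m\not\equiv i \pmod r$. Put $\Gamma=(J_\kappa)_{<m}$, with its monomial $\mathcal O$-basis $g_0,\dots,g_{m-1}$.

*Step 1: a larger family.*

Let $T$ be the vector space of pairs $t=(\nu,\phi)$ of $\mathcal O$-linear maps, where $\nu:\Gamma\to\Gamma$ has degree $-1$ and $\phi:\Gamma\to\mathcal O$ has degree $m-1$.

Let $\mathcal F$ be the projective variety of collections $(L_j)_{j\ne i}$ satisfying
$$\Gamma_j\subset L_j\subset\Gamma[u^{-1}]_j,\qquad \dim L_j/\Gamma_j\le|\kappa|,\qquad u^sL_j\subset L_{j+s}.$$
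Let $B\subset T\times\mathcal F$ be defined by
$$u^s\nu L_j\subset L_{j+s-1},\qquad \phi(L_j)\subset\mathcal O .$$
In both displays $s\ge0$, and only indices different from $i$ occur. On $B$ take
$$E=L_{i+1}/u^2L_{i-1},\qquad \eta=u\nu,\qquad S=\text{the image of }u\Gamma_i .$$
Then $\eta S=0$. All these data depend only on $t$ modulo a fixed large power of $u$. We truncate $T$ accordingly, so that it is finite-dimensional, and use polynomial representatives when needed.

A point of $Y'_B$ determines $L_i$ by $K=uL_i/u^2L_{i-1}$. The conditions on $K$ say that $\nu L_{i+1}\subset L_i$ and $\nu L_i\subset L_{i-1}$. The inclusion $\phi(L_i)\subset\mathcal O$ is automatic, because $\phi(L_i)\subset u^{-1}\mathcal O$ has degree $i+m-1\not\equiv-1$.

So $Y'_B$ parametrizes pairs $(t,L)$, where $L$ is a graded $\nu$-stable lattice with $\phi(L)\subset\mathcal O$, and $L_j$ contains $\Gamma_j$ with codimension at most $|\kappa|$ for $j\ne i$. The subvariety $Y_B$ is given by the further condition $L_i\supset\Gamma_i$.

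*Step 2: $\gamma_B$ is bijective.*

The group $G$ of graded automorphisms of $\Gamma$ is a parahoric group, and it acts on all these data. The variety $\mathcal F$ is a closed $G$-stable subvariety of a finite union of partial affine flag varieties. It is therefore paved by Iwahori orbits $C$. Each orbit contains a point whose spaces $L_j$ are spanned by monomials $u^ag_b$. The orbit map from the pro-unipotent radical has a section, so $B$ and its data are trivial over $C$.

At the monomial point, $E$ has a basis $w_b=u^{a_b}g_b$, indexed by a subset of the indices $b$. Each $b$ occurs at most once, because $u^rL_{i+1}\subset u^2L_{i-1}$. Since $w_b\notin u^2\Gamma_{i-1}$, we have $a_b\le1$. The space $S$ is spanned by the $w_b$ with $a_b=1$.

The fibre of $B$ over this point is a vector space. On it, $\eta=u\nu$ strictly raises $a_b$. We claim that every endomorphism of $E$ with this property occurs.

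Since $u^{-2}w_b\notin L_{i-1}$, a monomial $u^cw_b$ of degree $j\ne i$ lies in $L_j$ exactly when $c\ge0$. Given $a_{b'}>a_b$, define $\nu w_b=u^{-1}w_{b'}$, let $\nu$ kill the other basis elements of $\Gamma$, and put $\phi=0$. This $\nu$ preserves $\Gamma$. For $s,c\ge0$ we have $u^s\nu(u^cw_b)=u^{s+c-1}w_{b'}$, and the only possible negative exponent gives degree $i$. So $(\nu,0)$ lies in the fibre, and it induces the matrix unit $w_b\mapsto w_{b'}$. This proves the claim.

Thus the part of $B$ over $C$ is the product of an affine space with the base in Lemma 6(d). Let $N_C$ be the rank of $E$ there. Right exactness, homotopy invariance and Lemma 6(d) give
$$\dim D\,CH(Y_B)\le\sum_C2^{N_C}=\dim CH(Y'_B).$$
The equality holds because $Y'_B$ is paved by that many affine spaces. By Lemma 6(b), $\gamma_B$ is bijective.

*Step 3: the family is constant over an open subset of $T$.*

For $t=(\nu,\phi)$ let $F_t=\det(v-\nu)\in R$. It is monic in $v$ and homogeneous of degree $-m$. Identify $R/F_t$ with $R_{<m}$, and let $\phi_0$ be the coefficient of $v^{m-1}$. The pairing $\phi_0(pq)$ on $R/F_t$ is perfect over $\mathcal O$. Hence there is a unique $\mathcal O$-linear map
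$$\iota_t:\Gamma\to R/F_t\qquad\text{with}\qquad \iota_t\nu=v\,\iota_t,\quad \phi_0\iota_t=\phi .$$
It preserves degrees and depends algebraically on $t$.

Let $T^\circ\subset T$ be the open set where $\operatorname{ord}_u\det\iota_t\le|\kappa|$. It contains the point given by $v$ and $\phi_0$ on $\Gamma=J_\kappa/v^mR$, where $\iota_t$ is the inclusion. So it is nonempty.

For $t\in T^\circ$, the image of $\iota_t$ is $J/F_tR$ for a graded ideal $J$ of colength at most $|\kappa|$. The numbers
$$d_j(J)-d_{j-1}(J)=\dim(R_{<m}/uR_{<m})_j-\dim(\Gamma/u\Gamma)_j$$
do not depend on $t$. By (R), $J=J_\kappa$. In particular $\iota_t\in G$ and $F_t\in J_\kappa$. Since $F_t$ has degree $-m\not\equiv i$, we even have $F_t\in J_{\kappa'}$.

By perfectness of the pairing, a $v$-stable lattice on which $\phi_0$ is integral lies in $R/F_t$. So $\iota_t$ identifies the fibre of $Y'_B$ over $t$ with the graded ideals containing $F_t$ and all $(J_\kappa)_j$, $j\ne i$. These are exactly the points of $X_{\kappa'}$. Writing $B^\circ$ for the preimage of $T^\circ$ in $B$, we obtain
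$$Y'_{B^\circ}\cong T^\circ\times X_{\kappa'},\qquad Y_{B^\circ}\cong T^\circ\times X_\kappa .$$

Under this identification $L$ becomes $I_{<m}$, and the map $E/K\to K$ becomes
$$(L/uL)_{i+1}\to(L/uL)_i,\qquad p\mapsto vp-\phi_0(p)F_t .$$
We have $I_{\le m}=I_{<m}\oplus\mathcal OF_t$, and $F_t$ does not have degree $i$. So this map is (7) for $j=i$. The Hecke correspondences are therefore those of $X_\kappa$ and $X_{\kappa'}$, multiplied by $T^\circ$.

Finally, pull-back $CH(X)\to CH(T^\circ\times X)$ is bijective for every $X$. It is surjective because $T^\circ$ is open in an affine space, and restriction to a point of $T^\circ$ is a left inverse. The proposition follows from Step 2 and Lemma 6(a),(c). ∎

**Lemma 8.** The relations (5) hold on $CH(X_{\kappa'})$.

*Proof.* Let $\ell=I/I^-$ have degree $i$. There is an exact sequence
$$0\to\ell\to I^-_{<m}/uI^-_{<m}\to I_{<m}/uI_{<m}\to\ell\to0, \tag{9}$$
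with the first copy of $\ell$ in degree $i+1$ and the last in degree $i$. The same holds with $\le m$. So passing to $I^-$ changes $[K_j]-[Q_j]$ by $-c_{ji}[\ell]$. The projection formula gives the second relation.

Let $j\ne i$. On $\mathbb P=\mathbb P(Q_j)\times_{X_{\kappa'}}\mathbb P^*(K_i)$, the two sections of §3 cut out the triples $I^-\subset I\subset I^+$. On this locus put $\ell_j=I^+/I$ and $\ell_i=I/I^-$. If $j=i-1$, multiplication by $u$ gives a section $\mathsf u$ of $\ell_j^*\otimes\ell_i$. If $j=i+1$, multiplication by $v$ gives such a section $\mathsf v$. For $r=2$ both are present. Where these sections vanish, there is an ideal $I''$ equal to $I^+$ in degree $j$ and to $I^-$ in the other degrees.

We claim that, before normalizing signs, both composites equal the following operation. Pull back to $\mathbb P$, apply the Gysin maps of all these sections, multiply by $c_1(\ell_j)^kc_1(\ell_i)^{k'}$, and push forward by $I''$. By (9), the first modification changes the bundles used by the second only in the following ways.

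* If $j=i-1$, then $Q_j(I^-)=\ker(Q_j\to\ell_i)$ and $K_i(I^+)=K_i/\ell_j$. In either order, the second projective bundle is a hyperplane subbundle. Its equation restricts to $\mathsf u$.
* If $j=i+1$, there are exact sequences $0\to\ell_i\to K_j(I^-)\to K_j\to0$ and $0\to Q_i\to Q_i(I^+)\to\ell_j\to0$. In either order, the Gysin map of the second section factors as that of the original section followed by that of $\mathsf v$.

Commutativity of Gysin maps proves the claim.

The normalizing sign of $e_{j,k}$ changes under $f_{i,k'}$ exactly when $j=i+1$. The sign of $f_{i,k'}$ changes under $e_{j,k}$ in exactly the same case. So the normalized operators also commute. ∎

### Conclusion of the proof

For a core $\kappa$, choose $\xi$ with $\xi_j-\xi_{j+1}=\beta_j(\kappa)$. We construct by induction an isomorphism $U(\xi)\cong CH(X_\kappa)$ of finite-dimensional spaces that commutes with all $e_{j,k},h_{j,k}$.

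For $\kappa=\emptyset$, both sides are $\mathbb C$ with the same operators.

By (8), passing from $\kappa$ to $\kappa'$ replaces $\xi$ by $s_i\xi$, and $\xi_i-\xi_{i+1}=\beta_i(\kappa)>0$. Propositions 5 and 7 give
$$U(s_i\xi)\cong D_iU(\xi)\cong D_iCH(X_\kappa)\cong CH(X_{\kappa'}).$$
The last space is finite-dimensional, being a quotient of $CH(Y'_B)$. Both ends are generated by the images of the previous spaces under the $f_{i,k}$, and both satisfy (5). So the isomorphism commutes with all $e_{j,k},h_{j,k}$.

The ideal defining $X(\lambda)$ is $J_\kappa$, with minimal generators
$$u^{\sum_{j\le s}(r-b_j)}\,v^{\sum_{j>s}b_j},\qquad 0\le s\le l .$$
The boundary of $\kappa$ is the word $0^{r-b_1}1^{b_1}\cdots0^{r-b_l}1^{b_l}$, where $0$ is a step right and $1$ is a step down. Since $b_1\ge\dots\ge b_l$, no $0$ is followed $r$ places later by a $1$. So $\kappa$ is a core.

All addable boxes of $\kappa$ have one degree $c$, and its removable boxes have degrees $c-b_j$. Hence $(\xi_{c+1},\dots,\xi_{c+r})$ is the lowest weight of $W(\lambda)$. Theorem 1 follows from (4) after shifting indices by $c$. ∎

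## 5. Proof of Theorem 2

The diagram automorphism exchanges $\omega_k$ and $\omega_{r-k}$, and it dualizes the characters of both $W(\lambda)$ and $P(\lambda)$. So it suffices to treat $m\omega_k$, and $m\omega_k+\omega_{k-1}$ with $k\ge2$. Write $X(\lambda)=X_\kappa$.

**Choice of weights.** We claim that $u$ and $v$ can be given generic positive integer weights with the following property.

$(*)$ In each degree $j\in\mathbb Z/r$, every box of $\kappa$ has smaller weight than every monomial of $J_\kappa$.

Exponents of equal degree differ by the lattice with basis $\rho=(r-k,-k)$ and $\sigma=(1,1)$. Perturb the weights $(k,r-k)$ slightly, so that $\rho$ has a small negative weight, and rescale to integers. The finitely many monomials relevant to $(*)$ are then ordered, within each degree, first by increasing $\sigma$-coordinate and then by decreasing $\rho$-coordinate.

The functions
$$\psi_\varepsilon(a,b)=\Big\lfloor\frac a{r-k}\Big\rfloor+\Big\lfloor\frac{b+\varepsilon}k\Big\rfloor$$
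on $\mathbb Z^2$ are invariant under $\rho$ and nondecreasing under $\sigma$. So their sublevel sets in $\mathbb N^2$ are initial segments in each degree.

For $m\omega_k$ we have $\kappa=\{\psi_0\le m-1\}$, which proves $(*)$.

For $m\omega_k+\omega_{k-1}$, the partition $\kappa$ consists of $\{\psi_1\le m\}$ and the boxes $\zeta=((m+1)(r-k),b)$ with $0\le b\le k-2$. These extra boxes have distinct degrees. Each satisfies $\psi_1(\zeta-\sigma)=m$ and $\zeta+\rho\notin\mathbb N^2$. So each is the next monomial in its degree, and $(*)$ holds again.

**Paving.** Graded ideals of a given colength form a smooth variety, being the fixed locus of a finite group on the smooth Hilbert scheme of the plane. The chosen weights define a $\mathbb C^*$-action. In colengths at most $|\kappa|$, its fixed points are the monomial ideals.

By [BB], the attracting set $C_\mu$ of $J_\mu$ is an affine space. It consists of the graded ideals supported at the origin whose ideal of lowest-weight terms is $J_\mu$.

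If $I\in C_\mu$ contains $J_\kappa$, then $\mu\subset\kappa$. Conversely, let $\mu\subset\kappa$ and $I\in C_\mu$. Every monomial $g\in J_\kappa$ is the lowest term of a homogeneous element of $I$. By $(*)$, the other terms of this element lie in $J_\kappa$. Since $I$ contains all monomials of large weight, descending induction gives $g\in I$.

Thus $X_\kappa=\bigsqcup_{\mu\subset\kappa}C_\mu$. Since $X_\kappa$ is projective, this is a paving. By Theorem 1,
$$\dim W(\lambda)=\#\{\mu:\mu\subset\kappa\}.$$

The boundary words of such $\mu$ are the binary words of length $rl$ with $\sum b_j$ ones, having at least $b_1+\dots+b_s$ ones among the first $sr$ letters for every $s$. Their number is $\dim P(\lambda)$. So the quotient constructed in [FL2] is all of $W(\lambda)$.

**Characters.** View a summand of $P(\lambda)$ as a walk with steps $a_j-k$, and give the step $a-k$ the weight $\operatorname{ch}\Lambda^aV$. The total weight of all walks of length $j$ ending at $c$ is $\operatorname{ch}\Lambda^{jk+c}(V^{\oplus j})$.

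For $m\omega_k$ we count nonnegative walks of length $m$ ending at $0$. Let $H(z)$ count the nonempty such walks that return to $0$ only at the end. The required series is $1/(1-H)$. Cutting a nonempty closed walk cyclically at its minima shows that all such walks are counted by $zH'/(1-H)$. Integrating gives the first formula, which is a form of Spitzer's identity [Sp].

For $m\omega_k+\omega_{k-1}$, including $k=1$, we count walks of length $m+1$ that end at $-1$ and are nonnegative before the last step. Every walk ending at $-1$ has exactly one cyclic rotation of this kind, namely the one starting just after its first minimum. This gives the second formula. This use of the cycle lemma for $P(\lambda)$ is indicated in [L]. ∎

## 6. Proof of Theorem 3

This section does not use the previous ones. Here $b=(4N,4N,3N,3N,2N,N,N)$. The diagram with these columns has $N$ rows of each of the lengths $7,5,4,2$. Put $n=18N$.

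**The upper bound for $P(\lambda)$.** Each summand of $P(\lambda)$ contains $\Lambda^nV$ exactly once. A summand is determined by the six sums $a_s+\dots+a_7$ with $2\le s\le7$. These are at most $14N$, $10N$, $7N$, $4N$, $2N$, $N$ respectively. So the multiplicity is at most $7840(N+1)^6$.

**A quotient of $W(\lambda)$.** Let $\mathcal A=\mathbb C[z_1,\dots,z_7]$ with $z_j=(x_j,y_j)$, and let $\mathcal A_+$ be its augmentation ideal. Consider the exterior algebra over $\mathcal A$ on generators $\theta_{c,j}$, where $1\le c\le r$ and $1\le j\le7$. Let $E_{cd}\otimes p$ act as the $\mathcal A$-linear derivation sending $\theta_{d,j}$ to $p(z_j)\theta_{c,j}$ and killing the other generators.

For the $i$-th row of the diagram, of length $k$, put $w_i=\theta_{i,1}\cdots\theta_{i,k}$. Let
$$w=\prod_iw_i,\qquad M=\mathcal A\cdot U(\mathfrak{gl}_r\otimes A)w .$$
The vector $w$ is killed by $\mathfrak n_+\otimes A$, and $(E_{ii}\otimes p)w=\sum_{j\le k}p(z_j)w$. The action of $\mathfrak{gl}_r$ is locally finite. So $M/\mathcal A_+M$ is a quotient of $W(\lambda)$.

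Let $\pi$ be the $\mathcal A$-algebra map to $\Lambda V\otimes\mathcal A$ given by $\theta_{c,j}\mapsto\theta_c$. It is $\mathfrak{gl}_r$-equivariant. The space $U(\mathfrak{gl}_r\otimes A)w_i$ lies in the span of the symmetrized products
$$\sum_{\tau\in S_k}\ \prod_{j=1}^kp_{\tau(j)}(z_j)\,\theta_{c_{\tau(j)},j}.$$
The map $\pi$ sends such a product to $\det(p_s(z_j))\,\theta_{c_1}\cdots\theta_{c_k}$.

A nonzero determinant of monomials in $k=2,4,5,7$ points has degree at least $1,4,6,11$ respectively. By the Leibniz rule, $\pi(M)$ lies in polynomial degrees at least $22N$. Hence the degree $22N$ component of $\pi$ factors through $M/\mathcal A_+M$. Its image has the form $\Lambda^nV\otimes\mathcal H$ with $\mathcal H\subset\mathcal A$. The multiplicity of $\Lambda^nV$ in $W(\lambda)$ is therefore at least $\dim\mathcal H$.

Since $r\ge22N$, we can assign distinct indices $c(i,s)>4N$ to the boxes $(i,s)$ of the diagram. Applying $\prod_{i,s}(E_{c(i,s),i}\otimes p_{i,s})$ to $w$, and then applying $\pi$, gives
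$$\pm\prod_{i,s}\theta_{c(i,s)}\cdot\prod_i\det\big(p_{i,s}(z_j)\big).$$
So $\mathcal H$ contains every product of monomial determinants of minimal degree, one for each row.

**Counting leading monomials.** Use the lexicographic order $x_7>y_7>x_6>\dots>y_1$. If $p_1<\dots<p_k$ lexicographically, with $x>y$, then $\det(p_s(z_j))$ has leading monomial $\prod_jp_j(z_j)$. The following increasing lists all have minimal degree.

| $k$ | lists $(p_1,\dots,p_k)$ |
|---|---|
| 2 | $(1,y)$, $(1,x)$ |
| 4 | $(1,y,y^2,x)$, $(1,y,x,xy)$, $(1,y,x,x^2)$ |
| 5 | $(1,y,y^2,x,xy)$, $(1,y,y^2,x,x^2)$ |
| 7 | $(1,y,y^2,y^3,x,xy,x^2)$, $(1,y,y^2,x,xy,xy^2,x^2)$, $(1,y,y^2,x,xy,x^2,x^2y)$, $(1,y,y^2,x,xy,x^2,x^3)$ |

In each line, subtract the exponent vector of the first list from those of the others. The resulting seven vectors are linearly independent. In a linear relation, the exponents of $z_7$ force two coefficients to vanish. The exponents of $z_6$, $z_5$, $z_4$ and $z_2$ then successively force one, one, two and one more to vanish.

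Choosing a multiset of $N$ lists from each line therefore gives products with pairwise distinct leading monomials. Hence
$$\dim\mathcal H\ge(N+1)^2\binom{N+2}2\binom{N+3}3\ge\frac{(N+1)^7}{12}.$$
This exceeds $7840(N+1)^6$ when $N\ge10^5$. ∎
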